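# The $p$-commensurator of a free group is finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-abelian free group of finite rank and let $p$ be a prime. We prove that the $p$-commensurator $\mathrm{Comm}_p(F)$ is finitely presented. We deduce that every non-abelian free pro-$p$ group of finite rank is an open subgroup of a compactly presented, abstractly simple, locally compact group. This answers a question recorded by Caprace and Monod and in the Kourovka Notebook.

## 1. Introduction

A subgroup of $F$ is *$p$-open* if it contains a normal subgroup of $F$ of $p$-power index. The group $\mathrm{Comm}_p(F)$ consists of the isomorphisms between $p$-open subgroups, modulo agreement on a $p$-open subgroup. It is a subgroup of the abstract commensurator $\mathrm{Comm}(F)$.

Let $\widehat F$ be the pro-$p$ completion of $F$. The following question arose from [BEW]. It is Problem 20.5.2 of [CM], part 2 of Problem 19.10 of [Ko], and Question 1 of [B+].

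> Is $\widehat F$ an open subgroup of a compactly generated, topologically simple, locally compact group?

**Previous results.** The best results I know of are due to Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel [B+]. The group $\mathrm{Comm}_p(F)$ embeds in the locally compact group $\mathrm{Comm}(\widehat F)$, in which $\widehat F$ is compact and open. Its closure there is $\mathcal C_p(F)=\mathrm{Comm}_p(F)\,\widehat F$. They prove the following.

* Each of $\mathrm{Comm}_p(F)$ and $\mathcal C_p(F)$ has an abstractly simple subgroup of index at most two [B+, Theorems C and F]. Compact generation is left open.
* Certain quotients $\widehat F/K_n$, with $\bigcap K_n=1$, are open subgroups of compactly generated simple groups [B+, Theorem H]. Whether some $K_n$ is trivial is left open.

The full group $\mathrm{Comm}(F)$ is not finitely generated [BB]. It even has a free abelian quotient of infinite rank [LB].

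**New results.**

**Theorem A.** *Let $F$ be free of finite rank $d\ge2$ and let $p$ be a prime.*

1. *If $d\ge5$ and $U\lhd F$ has index $p$, then $\mathrm{Comm}_p(F)=\langle \mathrm{Aut}(F),\mathrm{Aut}(U)\rangle$.*
2. *For every $d\ge 2$, the group $\mathrm{Comm}_p(F)$ is finitely presented.*

**Theorem B.** *For every prime $p$ and every finite $d\ge2$, the free pro-$p$ group of rank $d$ is an open subgroup of an abstractly simple, totally disconnected, locally compact group that is compactly presented. In particular, the question above has a positive answer.*

Simplicity is quoted from [B+]. The finiteness properties are new. The answer to the question as posed needs only §§2–3 and the first part of §9.

**Method.** Bering and Studenmund [BS, §3] embed Hall's universal group in $\mathrm{Comm}(F)$ as follows. They let a group act on some petals of a rose, and unroll a spare petal into a cyclic cover. The action becomes a diagonal action on several copies of those petals, which sits inside a larger group.

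We unroll several spare petals at once. Two directions give a row diagonal and a column diagonal, and their commutator acts on a single copy. This proves finite generation. Many directions allow us to derive the relations as well. One further spare petal, used exactly as in [BS], handles the relations that commutators do not detect (§7).

Commutator arguments of this kind are familiar from topological full groups [Ma] and Steinberg groups [KM].

## 2. Preliminaries

Put $G=\mathrm{Comm}_p(F)$. This group does not change when $F$ is replaced by a $p$-open subgroup. The $p$-open subgroups are those reached from $F$ by finite chains of normal subgroups of index $p$.

Roots in $F$ are unique. So $\mathrm{Aut}(L)$ embeds in $G$ for every $p$-open $L$, and we regard it as a subgroup of $G$. We identify $F$ with its group of inner automorphisms. Let $\det_L$ be the determinant on $H_1(L)$, and let $\mathrm{SAut}(L)$ be its kernel. For $H\le L$ put $\mathrm{Aut}(L,H)=\mathrm{Aut}(L)\cap \mathrm{Aut}(H)$. This is the stabilizer of $H$ in $\mathrm{Aut}(L)$, so it has finite index in $\mathrm{Aut}(L)$.

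Call $H$ *elementary of corank $j$* in $L$ if $H\lhd L$ and $L/H\cong\mathbb F_p^j$. In that case define:

* $P(L,H)$, the subgroup of $\mathrm{Aut}(L,H)$ acting trivially on $L/H$;
* $R(L,H)$, the largest perfect subgroup of $P(L,H)$.

The group $R(L,H)$ is normal in $P(L,H)$ and lies in $\mathrm{SAut}(L)\cap\mathrm{SAut}(H)$. If $H\le L'\le L$, then $P(L,H)\le P(L,L')\cap P(L',H)$, and the same holds for $R$.

We use three standard facts.

**(F1)** The group $\mathrm{Aut}(F_n)$ is finitely presented (Nielsen). For $n\ge3$, the group $\mathrm{SAut}(F_n)$ is perfect. It has a presentation whose generators are the Nielsen moves $b\mapsto bc^{\pm1}$ and $b\mapsto c^{\pm1}b$, and in which each relation involves at most four basis elements. For $n\ge5$, we have $H_2(\mathrm{SAut}(F_n);\mathbb Z)=\mathbb Z/2$. See [Ge].

**(F2)** The kernel of $\mathrm{Aut}(F_n)\to \mathrm{GL}_n(\mathbb Z)$ is generated by the maps $b\mapsto cbc^{-1}$ and $b\mapsto b[c,c']$, for distinct basis elements $b,c,c'$ (Magnus; see [LS, §I.4]).

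**(F3)** If $K$ is free of finite rank greater than $j$, then $\mathrm{Aut}(K)$ is transitive on epimorphisms $K\to\mathbb F_p^j$. Hence it is transitive on chains of elementary subgroups with prescribed coranks at most $j$. Also $\mathrm{Aut}(K,H)\to\mathrm{GL}(K/H)$ is onto when $H$ has corank $j$. All this holds because the image of $\mathrm{Aut}(K)$ on $H_1(K;\mathbb F_p)$ contains the special linear group.

### Two determinants

Let $H$ be elementary in $L=\langle x\rangle*B$, with $x\in H$. For $b\in B$, define elements of $P(L,H)$ that fix $B$ pointwise by
$$\varepsilon_x:x\mapsto x^{-1},\qquad \gamma_{x,b}:x\mapsto bxb^{-1}.$$
The group $H$ has a basis made of a basis of $B\cap H$ and one conjugate of $x$ for each element of $L/H$. Therefore
$$\det\nolimits_H\varepsilon_x=(-1)^{[L:H]},\qquad \det\nolimits_H\gamma_{x,b}=\text{the sign of translation by $b$ on }L/H.\tag{1}$$
The second sign is $1$ if $p$ is odd. It is $-1$ if $[L:H]=2$ and $b\notin H$.

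### Graphs

Let $Y$ be a finite connected graph with base vertex $0$. Let $\mathcal A(Y)$ be the group of vertex-fixing automorphisms of its fundamental groupoid, which is the free groupoid on the edges. Let $\mathcal A^+(Y)$ be the subgroup with determinant $1$ on $H_1(Y)$. For a connected subgraph $Y'$, extension by the identity gives $\mathcal A(Y')\le\mathcal A(Y)$ and preserves determinants. Restriction gives a homomorphism
$$r:\mathcal A(Y)\to\mathrm{Aut}(\pi_1(Y,0)).$$

A spanning tree $T$ gives paths $u_v$ from $0$ to each vertex $v$. It also gives a basis $y_e=u_{o(e)}\,e\,u_{t(e)}^{-1}$ of $\pi_1(Y,0)$, indexed by the edges outside $T$. The pointwise stabilizer of $T$ maps isomorphically under $r$ onto $\mathrm{Aut}(\pi_1(Y,0))$.

The kernel of $r$ is a direct product of copies of $\pi_1(Y)$, one for each vertex $v\ne0$. The factor at $v$ consists of the *pushes* along loops $w$ at $v$. A push appends $w$ to every edge ending at $v$ and prepends $w^{-1}$ to every edge starting at $v$. For $n\ge3$, the group $\mathrm{SAut}(F_n)$ is perfect and has trivial coinvariants on $\mathbb Z^n$. So $\mathcal A^+(Y)$ is perfect whenever $\pi_1(Y)$ has rank at least $3$.

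Let $e$ be an oriented edge and $w$ a loop at $t(e)$ that avoids $e$. Write $\rho(e,w)$ for the automorphism $e\mapsto ew$ that fixes the other edges. If $y$ is another edge that is a loop at $t(e)$, and $w$ also avoids $y$, then
$$\rho(e,w)=\rho(e,y)^{-1}\,\rho(y,w)\,\rho(e,y)\,\rho(y,w)^{-1}.\tag{2}$$
Taking $Y$ to be a rose, we use the same notation for free groups.

Now let $K$ be $p$-open, with a chosen basis of *letters*. Let $\theta:K\to E$ be an epimorphism onto an $\mathbb F_p$-space, with kernel $H$. The *Cayley graph* $Y$ has vertex set $E$, and an edge $b_v$ from $v$ to $v+\theta(b)$ for each letter $b$ and each $v\in E$. For a subspace $C\le E$ put
$$K_C=\theta^{-1}(C)=\pi_1(Y/C,0).$$
If $g\in\mathcal A(Y)$ commutes with the translations by $C$, then $g$ descends to $Y/C$ and $r(g)\in P(K_C,H)$. Conversely, an element of $\mathcal A(Y/C)$ that preserves the value of $\theta$ on paths lifts uniquely to such a $g$.

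## 3. Finite generation

**Lemma 3.1.** *Let $K$ have rank at least $5$, and let $H$ be elementary of corank $2$ in $K$. Let $L_1\neq L_2$ lie strictly between $H$ and $K$. Then $\mathrm{SAut}(H)\le\langle\mathrm{Aut}(L_1),\mathrm{Aut}(L_2)\rangle$.*

*Proof.* Put $D_i=L_i/H$. By (F3), choose a basis of $K$ in which $a_1,a_2$ map to generators of $D_1,D_2$ and all other letters lie in $H$. Call those other letters *petals*. There are at least three of them.

Let $Y$ be the Cayley graph, with a spanning tree $T$. The tree uses only the letters $a_1,a_2$. Let $J\le\mathcal A(Y)$ be generated by the elements that commute with $D_1$ or with $D_2$. It suffices to show that $r(J)$ contains $\mathrm{SAut}(H)$.

(a) Let $x,y,z$ be distinct petals and let $v$ be a vertex. The elements
$$\prod_{u\in v+D_1}\rho(x_u,y_u)\qquad\text{and}\qquad\prod_{u\in v+D_2}\rho(y_u,z_u)$$
lie in $J$. The two cosets meet only at $v$. So by (2), the commutator of these elements gives $\rho(x_v,z_v)\in J$.

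(b) Let $e$ be an oriented edge with letter $b$, ending at $v$, and let $x\ne b$ be a petal. Choose a petal $y\ne x,b$. The product of all translates of $\rho(e,y_v)$ lies in $J$. Its commutator with $\rho(y_v,x_v)$ gives $\rho(e,x_v)\in J$.

(c) Let $f\notin T$ be an edge with letter $b$. Let $x\neq b$ be a petal and let $v$ be a vertex. The loop $w=u_v^{-1}y_fu_v$ spells a word $\bar w\in H$ in $a_1,a_2,b$. Choose a petal $y\ne x,b$. The lift of $y\mapsto y\bar w$ lies in $J$, and it conjugates $\rho(x_v,y_v)$ to $\rho(x_v,y_vw)$. Hence $\rho(x_v,w)\in J$.

Now let $e,f$ be distinct edges outside $T$, with $e$ oriented either way, and put $v=t(e)$. Choose a petal $x$ different from the letters of $e$ and $f$. By (b), (c) and (2), we have $\rho(e,u_v^{-1}y_fu_v)\in J$. This element induces the Nielsen move $y_e\mapsto y_ey_f$. Such moves generate $\mathrm{SAut}(H)$. ∎

*Proof of Theorem A(1).* Let $J=\langle\mathrm{Aut}(F),\mathrm{Aut}(U)\rangle$. We show by induction on the index that $\mathrm{Aut}(H)\le J$ for every $p$-open $H$. For index $1$ or $p$ this follows from (F3).

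Otherwise choose $p$-open subgroups $H\lhd L\lhd K$, each of index $p$ in the next. After conjugating $H$ by an element of $\mathrm{Aut}(L)\le J$, we may assume that $K/H\cong\mathbb F_p^2$. Lemma 3.1 then gives $\mathrm{SAut}(H)\le J$. By (1), the group $\mathrm{Aut}(L,H)$ contains an element with $\det_H=-1$. So $\mathrm{Aut}(H)\le J$.

By (F3) and induction along chains, $p$-open subgroups of equal index are conjugate under $J$. The domain and range of an element of $G$ have equal index, by Schreier's formula. Hence $G=J$. ∎

## 4. Generators for stabilizers

**Lemma 4.1.** *Let $H$ be elementary in $L=F(X)*B$, where $X\subset H$ and $|X|\ge3$. Then $R=R(L,H)$ contains $\mathrm{SAut}(F(X))$. For $x\in X$ and $b\in B$, the class of $\gamma_{x,b}$ in $P(L,H)/R$ depends only on $bH$, and not on $x$. This class has order dividing $p$, and it is trivial if $b\in H$.*

*Proof.* The group $\mathrm{SAut}(F(X))$ is a perfect subgroup of $P(L,H)$, so it lies in $R$. By (2) and the normality of $R$, the maps $x\mapsto xw$ and $x\mapsto wx$ lie in $R$ for $w\in B\cap H$. So $\gamma_{x,w}\in R$ for such $w$. Also $\gamma_{x,b}\gamma_{x,b'}=\gamma_{x,b'b}$. Finally, a signed permutation in $\mathrm{SAut}(F(X))$ conjugates $\gamma_{x,b}$ to $\gamma_{x',b}$. ∎

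**Lemma 4.2.** *Let $H\lhd L$ have index $p$. Let $\mathcal B$ be a basis of $L$ with at least six letters in $H$, and fix $x\in\mathcal B\cap H$ and $a\in\mathcal B\setminus H$. For $S\subset\mathcal B$, let $R_S$ be the largest perfect subgroup of $P(L,H)\cap\mathrm{Aut}(F(S))$, where $\mathrm{Aut}(F(S))$ fixes $\mathcal B\setminus S$. Then:*

1. *$R(L,H)$ is generated by the groups $R_S$ with $|S|\le6$;*
2. *$P(L,H)$ is generated by $R(L,H)$ and the commuting elements $\varepsilon_x$ and $\gamma_{x,a}$.*

*Proof.* Write $P=P(L,H)$ and $\gamma=\gamma_{x,a}$. A *slide* of a letter $b$ is a map $\rho(b^{\pm1},w)$ with $w\in H\cap F(\mathcal B\setminus\{b\})$. Let $\Delta$ be the group generated by all slides.

By Schreier's method, $H\cap F(\mathcal B\setminus\{b\})$ is generated by words $w$ in at most two letters. Given such a $w$, let $S$ consist of $b$, the letters of $w$, and three further letters $y,z,z'\in H$. Then $\rho(z,y)\in \mathrm{SAut}(F(y,z,z'))\le R_S$. Two applications of (2) give first $\rho(b^{\pm1},y)\in R_S$ and then $\rho(b^{\pm1},w)\in R_S$. Thus
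$$\Delta\le\langle R_S:|S|\le6\rangle\le R(L,H).$$
It now suffices to find $\Delta'\le\Delta$, normal in $P$, with $P=\Delta'\langle\varepsilon_x,\gamma\rangle$. Indeed, $P/\Delta'$ is then abelian, which forces $R(L,H)\le\Delta'$.

*Definition of $\Delta'$.* Replace each letter $b\ne a$ by the element $ba^{-i}\in H$ with $0\le i<p$. This gives a basis $\{a\}\cup X$ with $X\subset H$, and it changes neither $\varepsilon_x$ nor $\gamma$. Let $\Delta'$ be generated by the slides of the new basis.

Fix $y\in\mathcal B\cap H$ with $y\ne x$. By (2), $\Delta'$ is generated by the slides of letters of $X$ and the two slides $a\mapsto ay$ and $a\mapsto ya$. Slides of letters of $X$ are also slides for $\mathcal B$. The last two differ from the corresponding slides for $\mathcal B$ by slides of letters of $X$. So $\Delta'\le\Delta$.

*Normalization.* Clearly $\varepsilon_x$ normalizes $\Delta'$. The elements $\gamma^{\pm1}$ conjugate slides of letters of $X$ to slides. If $\rho$ is one of the two slides of $a$ above, then $\rho\gamma\rho^{-1}=\gamma_{x,\rho(a)}$, which differs from $\gamma$ by slides of $x$. So $\gamma$ normalizes $\Delta'$.

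*Generation.* The group $\Delta'\langle\varepsilon_x,\gamma\rangle$ contains the generators in (F2) for the new basis. Each of them is a product of slides, or is conjugate to $\gamma$ under $\mathrm{SAut}(F(X))\le\Delta'$. So we only need to treat matrices.

Let $\alpha:L\to\mathbb Z$ be the exponent sum of $a$, and let $g\in P$. Then $\alpha\circ g$ takes a value $m\equiv1\pmod p$ on $a$. Its values on $X$ form a vector $p\mathbf n$, with $\gcd(m,\mathbf n)=1$. By multiplying $g$ on the right by slides, we can:

* apply any element of $\mathrm{SL}_{|X|}(\mathbb Z)$ to $\mathbf n$;
* add $\pm m$ to a coordinate of $\mathbf n$;
* add $\pm p$ times a coordinate of $\mathbf n$ to $m$.

Change $\mathbf n$ successively to $(n_1,0,\dots,0)$, to $(n_1,m,0,\dots,0)$ and to $(1,0,\dots,0)$. Then change $m$ to $1$, and finally $\mathbf n$ to $0$. Now $g$ preserves $\alpha$. Its matrix is therefore a product of matrices of slides and of $\varepsilon_x$. ∎

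## 5. A localization lemma

In §§5–7, fix any group homomorphism $\pi:\Gamma\to G$. A *lift* of a subgroup $Q\le G$ is a homomorphism $s:Q\to\Gamma$ with $\pi s=\mathrm{id}$.

The next lemma recovers one factor of a product from lifts of its diagonals. It uses the following data.

* A perfect subgroup $Q\le G$, and a finite $\mathbb F_p$-space $C$ of dimension at least $5$.
* Homomorphisms $\iota_c:Q\to G$ for $c\in C$, whose images commute for distinct $c$. The map $\iota_0$ is the inclusion.
* A map $\tau$ from the periodic functions $f:C\to Q$ to $\Gamma$. Here *periodic* means invariant under translation by some line, that is, some one-dimensional subspace.

We require that $\tau$ be a homomorphism on the $D$-invariant functions for each line $D$, and that
$$\pi\tau(f)=\prod_{c\in C}\iota_c(f(c)).$$

For $A\subset C$, let $M_A$ be generated by the elements $\tau(f)$ with $f$ supported in $A$. Put
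$$N=\bigcap_{A\text{ a linear hyperplane}}M_A,\qquad \Sigma(Q,C)=[N,N].$$

**Lemma 5.1.** *The group $\Sigma=\Sigma(Q,C)$ is perfect, and $\pi$ maps it onto $Q$ with central kernel.*

*Let $Q'\le Q$ be perfect and let $C'\le C$ have dimension at least $5$. Restrict the data, extending functions by $1$. Then $\Sigma(Q',C')\le\Sigma(Q,C)$, with equality if $Q'=Q$.*

*Proof.* Write $q^B$ for the function equal to $q$ on $B$ and to $1$ elsewhere. Put $M=M_C$.

*Generators.* Let $A$ be $C$ or an affine hyperplane. We claim that $M_A$ is generated by the elements $\tau(q^B)$, where $B$ is an affine hyperplane of $A$.

A $D$-invariant function supported in $A$ is a product of functions $q^\ell$, where $\ell\subset A$ is a coset of $D$. Each such $\ell$ is an intersection of $D$-invariant hyperplanes of $A$. Since $Q$ is perfect and $[q^B,q'^{B'}]=[q,q']^{B\cap B'}$, the claim follows. In particular, $M$ is perfect.

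*Commutation.* Let $A_1,\dots,A_p$ be a parallel class of affine hyperplanes. Any two affine subspaces of codimension two are invariant under a common line, because $\dim C\ge5$. Hence the groups $M_{A_i}$ commute pairwise.

They also generate $M$. Indeed, for a hyperplane $B$ we have $q^B=\prod_iq^{B\cap A_i}$, and all these functions are invariant under a common line. It follows that each $M_{A_i}$ is normal in $M$.

*Perfectness.* Let $M'$ be generated by the groups $M_A$ for affine hyperplanes $A$ missing $0$. Then $M'$ is normal in $M$ and centralizes $N$.

Every affine line missing $0$ lies in a hyperplane missing $0$. So $\tau(f)\in\tau(f(0)^C)M'$ for every periodic $f$. Thus $q\mapsto\tau(q^C)$ maps $Q$ onto $M/M'$.

For each linear hyperplane $A$, the normal subgroup $M_A$ maps onto the perfect group $M/M'$. The iterated commutator of all these subgroups therefore maps onto $M/M'$ too, and it lies in $N$. Hence $N$ and $\Sigma$ both map onto $M/M'$. So $N=\Sigma\,(N\cap M')$, with $N\cap M'$ central in $N$. Taking commutators shows that $\Sigma$ is perfect.

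*Image and kernel.* Let $J=\langle\iota_c(Q):c\ne0\rangle$, which centralizes $Q$. We have $\pi(M)\le QJ$ and $\pi(M')\le J$. Every $c\neq0$ is missed by some linear hyperplane, so $\pi(N)$ centralizes $J$. Consequently $\pi(\Sigma)\le[\pi(N),QJ]\le Q$.

If $\sigma\in\Sigma\cap\tau(q^C)M'$, then $\pi(\sigma)\in qJ\cap Q\subset qZ(Q)$. Every $q$ occurs in this way. So $\pi(\Sigma)Z(Q)=Q$, and perfectness gives $\pi(\Sigma)=Q$.

If $\pi(\sigma)=1$, then $q\in Z(Q)$. So $\sigma$ is central modulo the central subgroup $\Sigma\cap M'$. The second centre of a perfect group equals its centre (Grün's lemma), so $\sigma$ is central.

*Restriction.* A linear hyperplane of $C$ either contains $C'$ or meets it in a linear hyperplane. This gives the inclusion. Equality for $Q'=Q$ holds because no proper subgroup of a perfect central extension of $Q$ maps onto $Q$. ∎

## 6. Extending lifts on the perfect parts

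**Proposition 6.1.** *Let $H$ be elementary of corank $j\ge83$ in a $p$-open subgroup $K$ of rank at least $6p^j$. Suppose that lifts $s_L$ of $\mathrm{SAut}(L)$ are given for all $L$ with $H<L\le K$, and that*
$$s_L=s_{L'}\ \text{ on }R(L',L)\quad\text{whenever }L\le L'.\tag{3}$$
*Then there is a lift $s_H$ of $\mathrm{SAut}(H)$ such that (3) also holds for $L=H$. Its image is generated by the groups $s_L(R(L,H))$ with $H<L\le K$.*

*Proof.* Put $E=K/H$. By (F3), choose a basis of $K$ in which every element of $E$, including $0$, is the image of at least six letters. Let $Y$ be the Cayley graph. Let $T$ consist of one edge from $0$ to each other vertex. Nielsen moves of $H$ will refer to the resulting basis $(y_e)$.

For a subspace $W\le E$, let $Y_W$ be the full subgraph on $W$. The group $H_W=\pi_1(Y_W,0)$ is generated by part of this basis.

**Step 1: local groups.** Let $Q_W\le\mathcal A(Y)$ be generated by $\mathcal A^+(Y_W)$ and all $\rho(e,w)$ such that:

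* $e$ is an oriented edge outside $Y_W$ with $t(e)\in W\setminus\{0\}$;
* $w$ is a loop in $Y_W$ at $t(e)$.

Then $Q_W=\big(\prod_e\pi_1(Y_W,t(e))\big)\rtimes\mathcal A^+(Y_W)$. This group is perfect, for the same reason as $\mathcal A^+(Y_W)$. If $W\le W'$, then $Q_W\le Q_{W'}$. Put $G_W=r(Q_W)$.

Consider a push of $Y$ at a vertex of $W\setminus\{0\}$, along a loop in $Y_W$. It is killed by $r$. It is also the product of the corresponding push of $Y_W$ with some of the generators $\rho(e,w)$. Hence $G_W$ is generated by $\mathrm{SAut}(H_W)$ and the elements $r(\rho(e,w))$. These edges $e$ are not in $T$. So *$G_W$ is generated by Nielsen moves*.

For $c\notin W$, the translate $c\cdot Q_W$ commutes with $Q_W$. Indeed, the subgraphs $Y_W$ and $c+Y_W$ are disjoint, and on an edge joining them the two groups act at opposite ends.

Suppose that $q\in Q_W$, that $r(q)=1$, and that $c\notin W$. Since $q$ fixes the tree edge $u_{-c}$, it acts trivially on $\pi_1(Y,-c)$. Hence $r(c\cdot q)=1$.

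Let $C\le E$ satisfy $C\cap W=0$ and $\dim C\ge5$. By the last two paragraphs, the formula
$$\iota_c(r(q))=r(c\cdot q)\qquad(c\in C)$$
defines homomorphisms $G_W\to G$ with commuting images.

Let $0\ne C'\le C$. The map $f\mapsto\prod_c\iota_c(f(c))$ sends the $C'$-invariant functions $C\to G_W$ into $P(K_{C'},H)$. These functions form a perfect group, so the image lies in $R(K_{C'},H)$. For such $f$ define
$$\tau(f)=s_{K_{C'}}\Big(\prod_c\iota_c(f(c))\Big).$$
This does not depend on $C'$: compare $C'$ with the space of all periods of $f$, and use (3).

Lemma 5.1 now gives a perfect central extension $\Sigma_W=\Sigma(G_W,C)\le\Gamma$ of $G_W$.

Suppose that $\dim W\le39$. Any admissible $C$ extends to a complement of $W$, and two complements meet in dimension at least $j-78\ge5$. By Lemma 5.1, $\Sigma_W$ is therefore independent of $C$. The same lemma gives $\Sigma_W\le\Sigma_{W'}$ whenever $W\le W'$ and $\dim W'\le39$.

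**Step 2: a central extension of $\mathrm{SAut}(H)$.** Call $W$ *small* if $\dim W\le13$. Put
$$\Sigma=\langle\Sigma_W: W\text{ small}\rangle,\qquad Z=Z(\Sigma)\cap\ker\pi.$$

Let $W,W'$ be small, and suppose that $\sigma\in\Sigma_W$ and $\sigma'\in\Sigma_{W'}$ have the same image under $\pi$. For each small $W''$, the element $\sigma^{-1}\sigma'$ is central in $\Sigma_{W+W'+W''}$. So it lies in $Z$.

Taking preimages therefore gives a well-defined map $\bigcup_{W\text{ small}}G_W\to\Sigma/Z$, which is a homomorphism on each $G_W$.

Each generator and each relation in (F1) involves at most four edges, so it lies in $\mathrm{SAut}(H_W)$ for some small $W$. We obtain a homomorphism $\mathrm{SAut}(H)\to\Sigma/Z$ that is a section of $\pi$. It is onto, since each $G_W$ is generated by Nielsen moves. Thus $\Sigma$ is a perfect central extension of $\mathrm{SAut}(H)$ with kernel $Z$.

**Step 3: for each line $D\le E$, we have $s_{K_D}(R(K_D,H))\le\Sigma$.** Choose a spanning tree of $Y/D$ made of edges at $0$. Lemma 4.2 applies to the resulting basis of $K_D$. So it suffices to treat $R_S$ with $|S|\le6$.

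The edges corresponding to $S$ have at most twelve endpoints. Hence they lie in $Y_W/D$ for some small $W\ge D$. Let $R_S$ act on the groupoid of $Y/D$, fixing the tree. This action lifts to a subgroup of $\mathcal A^+(Y_W)$ that commutes with $D$. In particular $R_S\le G_W$.

Let $C$ be a complement of $W$, and let $D'\le C$ be a line. For a $D'$-invariant function $f:C\to R_S$, the product $\prod_c\iota_c(f(c))$ lies in $R(K_{D+D'},H)$. On that group, (3) gives
$$s_{K_{D'}}=s_{K_{D+D'}}=s_{K_D}.$$
So $\Sigma(R_S,C)$ lies in the image of $s_{K_D}$. Since it maps onto $R_S$, we conclude that
$$s_{K_D}(R_S)=\Sigma(R_S,C)\le\Sigma_W.$$

**Step 4: $Z=1$.** Fix a line $D$. Take a basis of $K_D$ containing letters $x,y,z\in H$ and $a\notin H$. Put
$$g_1=\varepsilon_x\varepsilon_y,\qquad g_2=\begin{cases}\varepsilon_x\varepsilon_z&\text{if $p$ is odd},\\ \gamma_{x,a}\gamma_{z,a}^{-1}&\text{if }p=2.\end{cases}$$
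These elements commute, and they lie in $R(K_D,H)$ by Lemma 4.1. By Step 3 they have commuting preimages in $\Sigma$.

On $H_1(H;\mathbb R)$ they act as commuting involutions of determinant $1$. Their $(-1)$-eigenspaces meet in a space of odd dimension. For odd $p$, this space is spanned by the $p$ classes $[a^ixa^{-i}]$. For $p=2$, it is spanned by $[x]-[axa^{-1}]$.

Diagonalize the two involutions simultaneously. Their preimages in the spin group are even Clifford monomials with an odd number of common factors, so they anticommute. Hence the double cover of $\mathrm{SL}(H_1(H;\mathbb R))$ pulls back to a central extension of $\mathrm{SAut}(H)$ in which preimages of $g_1,g_2$ do not commute. The same is then true in the universal central extension.

So $\Sigma$ is not the universal central extension. Since $H_2(\mathrm{SAut}(H);\mathbb Z)=\mathbb Z/2$, this forces $Z=1$.

Put $s_H=(\pi|_\Sigma)^{-1}$. Step 3 gives (3) for the pairs $H<K_D$. It follows for every $L\ge K_D$, because $R(L,H)\le R(L,K_D)\cap R(K_D,H)$. Finally, every value of $\tau$ lies in some $s_L(R(L,H))$, which gives the last assertion. ∎

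## 7. Extending lifts fully

From now on $k=83$. To obtain agreement on whole stabilizers, we descend one level further along a spare petal.

**Proposition 7.1.** *Let $K$ be $p$-open of rank at least $6p^{k+1}$. Suppose that lifts $s_L$ of $\mathrm{Aut}(L)$ are given for all elementary $L\le K$ of corank less than $k$. Suppose also that $s_L=s_{L'}$ on $\mathrm{Aut}(L',L)$ whenever $L\le L'$.*

*Let $H$ be elementary of corank $k$ in $K$. Then there is a lift of $\mathrm{Aut}(H)$ that agrees with $s_L$ on $\mathrm{Aut}(L,H)$ whenever $H<L\le K$.*

*Proof.* Apply Proposition 6.1 to every elementary subgroup of corank $k$, and then to every elementary subgroup of corank $k+1$. We now have lifts of $\mathrm{SAut}(L)$ satisfying (3) in all coranks up to $k+1$. Write $\Lambda_L=s_L(\mathrm{SAut}(L))$.

For the given $H$, use the basis of $K$ and the graph $Y$ from §6. Fix six letters $x,x',x'',z_1,z_2,z_3$ in $H$, and put $X=\{x,x',x''\}$. For $z\in\{z_1,z_2,z_3\}$ and $H\le L\le K$, let $L^z$ consist of the elements of $L$ whose exponent sum in $z$ is divisible by $p$. Then $L^z$ is elementary in $K$, with corank one more than that of $L$.

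Let $L=K_C$ with $C\ne0$. The letters of $X$ are loops at the base vertex of $Y/C$. So $L=F(X)*B$, where $B$ is the fundamental group of the rest of that graph. For each letter $a$ with $\theta(a)\in C\setminus\{0\}$, let $\gamma(L,a)\in P(L,H)$ be the automorphism $\gamma_{x,a}$ for this splitting. Let $\Theta\le\Gamma$ be generated by all the elements $s_L(\gamma(L,a))$.

**Step 1: $\Theta\le\Lambda_{H^z}$ for each $z$.** Let $\gamma=\gamma(L,a)$. Since $a\in L^z$, Lemma 4.1 gives $\gamma\in R(L,L^z)$.

Unrolling the petal $z$ gives
$$L^z=F\Big(\bigcup_{i=0}^{p-1}z^iXz^{-i}\Big)*(B\cap L^z).$$
On this group $\gamma$ acts diagonally, as
$$\prod_{i=0}^{p-1}\gamma_{z^ixz^{-i},\,z^iaz^{-i}}.$$
There are $p$ factors, and the elements $z^iaz^{-i}$ are congruent modulo $H^z$. So Lemma 4.1 gives $\gamma\in R(L^z,H^z)$. By (3),
$$s_L(\gamma)=s_{L^z}(\gamma)=s_{H^z}(\gamma).$$

**Step 2: the action of $\Theta$ on $\Lambda_H$.** Let $Y^z$ be $Y$ with all $z$-loops removed. Put $V_z=r(\mathcal A(Y^z))$ and
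$$V_z^+=r(\mathcal A^+(Y^z))=V_z\cap\mathrm{SAut}(H).$$
The group $V_z^+$ is perfect and preserves the exponent sum in $z$. So it lies in $R(H,H^z)$, and $s_H=s_{H^z}$ on it.

We have $\pi(\Theta)\le V_z$. By Step 1, every $t\in\Theta$ satisfies $t=s_{H^z}(\pi(t))$. It follows that:

* $\Theta$ normalizes $s_H(V_z^+)$;
* every $t\in\Theta$ with $\det_H\pi(t)=1$ lies in $\Lambda_H$.

A Nielsen move involves only two edges outside $T$, so it lies in one of the three groups $V_{z_i}^+$. Hence $\Theta$ normalizes $\Lambda_H$. By the second point, $\pi$ is injective on $\Lambda_H\Theta$.

**Step 3: the lift.** If $p=2$, put $\Lambda=\Lambda_H\Theta$.

If $p$ is odd, then $\Theta\le\Lambda_H$ by (1) and Step 2. Let $\varepsilon\in P(K,H)$ invert the letter $x$ of $K$ and fix the other letters. For each $L>H$, the involution $s_K(\varepsilon)=s_L(\varepsilon)$ normalizes $s_L(R(L,H))$. These groups generate $\Lambda_H$, so $s_K(\varepsilon)$ normalizes $\Lambda_H$. Put $\Lambda=\Lambda_H\langle s_K(\varepsilon)\rangle$.

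In both cases, (1) and Step 2 show that $\pi:\Lambda\to\mathrm{Aut}(H)$ is an isomorphism. Its inverse is the required lift, provided that $s_L(\mathrm{Aut}(L,H))\le\Lambda$ for every $L>H$. We check this in three stages.

First let $[L:H]=p$. By Lemma 4.2, $P(L,H)$ is generated by $R(L,H)$, one element $\gamma(L,a)$, and any element of $P(L,H)$ with $\det_L=-1$. For odd $p$, take this last element to be $\varepsilon$. For $p=2$, take it to be $\gamma(L',a')$, where $[L':L]=2$ and $a'\notin L$. Its determinant is $-1$ by (1). The lifts of all these generators lie in $\Lambda$, so
$$s_L(P(L,H))\le\Lambda\qquad\text{when }[L:H]=p.\tag{4}$$

Next, $\mathrm{GL}(E)$ is generated by elements that fix a nonzero vector. By (F3), $\mathrm{Aut}(K,H)$ is therefore generated by its intersections with the groups $P(K_D,H)$, for lines $D$. So (4) gives $s_K(\mathrm{Aut}(K,H))\le\Lambda$.

Finally, let $L>H$ be arbitrary. By (F3), each element of $\mathrm{Aut}(L,H)$ is a product $gg'$ with $g\in\mathrm{Aut}(K,H)\cap\mathrm{Aut}(L)$ and $g'\in P(L,H)$. We have $s_L(g)=s_K(g)\in\Lambda$. For any line $D\le L/H$, we have $s_L(g')=s_{K_D}(g')\in\Lambda$ by (4). ∎

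## 8. The finite presentation

*Proof of Theorem A(2).* After passing to a $p$-open subgroup, assume that $F$ has rank at least $6p^{k+1}$.

Choose a chain $F=H_0>H_1>\cdots$ such that $H_j$ is elementary of corank $j-i$ in $H_i$ whenever $0\le j-i\le k$. To construct it, given $H_n$, put $K=H_{\max(0,n+1-k)}$. Then take $H_{n+1}$ to be a subgroup of index $p$ in $H_n$ containing $K^p[K,K]$.

Let $\Gamma$ be the free product of $\mathrm{Aut}(H_0),\dots,\mathrm{Aut}(H_{k-1})$, with the two copies of $\mathrm{Aut}(H_i,H_j)$ identified for all $i<j<k$. The factors are finitely presented and the identified subgroups are finitely generated. So $\Gamma$ is finitely presented. The natural map $\pi:\Gamma\to G$ is onto, by Theorem A(1). We prove that it is injective.

**Lifts at all levels.** We claim that there are lifts $s_n$ of $\mathrm{Aut}(H_n)$ for all $n$, equal to the natural ones for $n<k$, such that
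$$s_i=s_j\ \text{ on }\mathrm{Aut}(H_i,H_j)\quad\text{whenever }0\le j-i<k.\tag{5}$$

Suppose that $s_0,\dots,s_n$ are given, with $n\ge k-1$. Put $m=n+1-k$ and $K=H_m$. By (F3), an elementary subgroup $L\le K$ of corank $j<k$ equals $g(H_{m+j})$ for some $g\in\mathrm{Aut}(K)$. Define
$$s_L(h)=s_m(g)\,s_{m+j}(g^{-1}hg)\,s_m(g)^{-1}.$$
By (5), this does not depend on $g$. For $L\le L'$, (F3) lets us use the same $g$ for both subgroups. So (5) gives the hypothesis of Proposition 7.1. That proposition, with $H=H_{n+1}$, provides $s_{n+1}$.

**Injectivity.** Put $\Gamma_n=s_n(\mathrm{Aut}(H_n))$. Form the directed graph with vertex set $\bigsqcup_n\Gamma/\Gamma_n$ and an edge $\delta\Gamma_n\to\delta\Gamma_{n+1}$ for all $\delta\in\Gamma$ and $n\ge0$. Its underlying graph is connected, since the groups $\Gamma_n$ generate $\Gamma$. Label the vertex $\delta\Gamma_n$ by the subgroup $\pi(\delta)H_n\pi(\delta)^{-1}$ of $G$.

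We establish three properties. In each it suffices to consider the vertex $\Gamma_n$.

(a) *The children of a vertex with label $L$ correspond bijectively, through their labels, to the normal subgroups of index $p$ in $L$.*

The children of $\Gamma_n$ are the cosets $s_n(g)\Gamma_{n+1}$ with $g\in\mathrm{Aut}(H_n)$. All the labels occur, by (F3). Children with equal labels are equal, by (5).

(b) *Two distinct children, with labels $L'$ and $L''$, have a common child with label $L'\cap L''$.*

By (F3), choose $g',g''\in\mathrm{Aut}(H_n)$ that take $(H_{n+1},H_{n+2})$ to $(L',L'\cap L'')$ and $(L'',L'\cap L'')$ respectively. Then $s_n(g')\Gamma_{n+2}=s_n(g'')\Gamma_{n+2}$, by (5).

(c) *Two descendants of a vertex that have the same label are equal.*

The two paths have the same length, because the label determines the index. We use induction on this length. If the first steps agree, the inductive hypothesis applies directly. Otherwise, take the common child given by (b). By (a), it has a descendant with the given label. By induction, that descendant equals the endpoint of each path.

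By (b), any two descendants of a vertex have a common descendant. By connectedness, so do any two vertices.

Let $\delta\in\ker\pi$, and let $v$ be a common descendant of $\Gamma_0$ and $\delta\Gamma_0$. Then $v$ and $\delta^{-1}v$ are descendants of $\Gamma_0$ with the same label. By (c), $\delta$ fixes $v$. So $\delta$ lies in a conjugate of some $\Gamma_n$. Since $\pi$ is injective on $\Gamma_n$, we get $\delta=1$. ∎

## 9. The simple groups

*Proof of Theorem B.* Let $F$ have rank $d$, and put $\mathcal C=\mathcal C_p(F)=G\widehat F$. By [B+, Theorem F], $\mathcal C$ has an abstractly simple subgroup $\mathcal S$ of index at most two.

**Openness and compact generation.** Finite-index subgroups of $\widehat F$ are open, by Serre's theorem. So $\mathcal S$ is open, and hence closed. For distinct letters $b,c$ of $F$, we have $c=b^{-1}\rho(b,c)\,b\,\rho(b,c)^{-1}$ in $G$. Thus $F\le[\mathcal C,\mathcal C]\le\mathcal S$, and so $\widehat F\le\mathcal S$.

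Theorem A(1), applied to a $p$-open subgroup of rank at least $5$, shows that $G$ is finitely generated. Hence $\mathcal C$ and $\mathcal S$ are compactly generated. This already answers the question in §1.

**Compact presentation.** A compact presentation has a compact generating set and relators of bounded length. Its existence passes to closed subgroups of finite index [CH, Chapter 8]. So it suffices to treat $\mathcal C$.

We first show that $G\cap\widehat F=F$. Let $u\in G\cap\widehat F$, and choose a $p$-open $U$ such that $uUu^{-1}$ is $p$-open in $F$. After multiplying $u$ on the left by an element of $F$, we may assume that $u\in\widehat U$. Then $uUu^{-1}$ has closure $\widehat U$, so it equals $U$.

Non-conjugate elements of a free group remain non-conjugate in some finite $p$-quotient [LS, Proposition I.4.8]. So $u$ preserves every conjugacy class of $U$. Such an automorphism of a free group is inner [Gr]. Hence $u\in U$, as required.

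Now take a finite presentation of $G$ with a symmetric generating set. Represent each generator $g$ by an isomorphism with $p$-open domain $U_g$. Let $\widetilde{\mathcal C}$ be the quotient of $G*\widehat F$ obtained by identifying the two copies of a basis of $F$ and imposing
$$gug^{-1}=g(u)\qquad\text{for each generator $g$ and each }u\in\widehat{U_g}.$$
Present $\widehat F$ by its multiplication table. Then $\widetilde{\mathcal C}$ is presented by relators of bounded length, on a generating set made of $\widehat F$ and a finite set.

Let $g\in G$. By induction on word length, there is an open subgroup $V\le\widehat F$ with $g^{-1}Vg\subset\widehat F$ in $\widetilde{\mathcal C}$. Since $\widehat F=FV$, we get $\widehat Fg\subset G\widehat F$. So $\widetilde{\mathcal C}=G\widehat F$. Because $G\cap\widehat F=F$ in $\mathcal C$, the natural surjection $\widetilde{\mathcal C}\to\mathcal C$ is injective. ∎

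**Corollary C.**

1. *The simple subgroup of index at most two in $\mathrm{Comm}_p(F)$ is finitely presented. It contains $F$ as a commensurated subgroup, and it contains a copy of $\mathrm{Aut}(F_n)$ for every $n$.*
2. *Let $d\ge5$, and let $\widehat U$ be an open subgroup of index $p$ in $\widehat F$. Then no nontrivial subgroup of $\widehat U$ is characteristic in both $\widehat U$ and $\widehat F$.*

*Proof.* (1) The subgroup exists by [B+, Theorem C], and it is finitely presented by Theorem A. It contains $[G,G]$. So it contains $F$, and also $\mathrm{SAut}(H)$ for $p$-open subgroups $H$ of arbitrarily large rank. Finally, $\mathrm{Aut}(F_n)$ embeds in $\mathrm{SAut}(F_m)$ for $m>n$.

(2) By Theorem A(1), such a subgroup is normal in $G\widehat F=\mathcal C$. It is therefore a proper normal subgroup of the simple group $\mathcal S$, and so is trivial. ∎

That $\mathrm{Aut}(F_n)$ embeds in some finitely presented simple group was first proved in [BFHZ], by a different construction.

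## References

**[B+]** Y. Barnea, M. Ershov, A. Le Boudec, C. D. Reid, M. Vannacci, T. Weigel, *On commensurators of free groups and free pro-$p$ groups*, arXiv:2507.04120.

**[BB]** L. Bartholdi, O. Bogopolski, *On abstract commensurators of groups*, J. Group Theory 13 (2010), 903–922.

**[BEW]** Y. Barnea, M. Ershov, T. Weigel, *Abstract commensurators of profinite groups*, Trans. Amer. Math. Soc. 363 (2011).

**[BFHZ]** J. Belk, F. Fournier-Facio, J. Hyde, M. C. B. Zaremsky, *Boone–Higman embeddings of $\mathrm{Aut}(F_n)$ and mapping class groups*, arXiv preprint, 2025.

**[BS]** E. A. Bering IV, D. Studenmund, *Hall's universal group is a subgroup of the abstract commensurator of a free group*, arXiv preprint, 2021.

**[CH]** Y. Cornulier, P. de la Harpe, *Metric Geometry of Locally Compact Groups*, EMS, 2016.

**[CM]** P.-E. Caprace, N. Monod, *Future directions in locally compact groups: a tentative problem list*, in *New Directions in Locally Compact Groups*, Cambridge Univ. Press, 2018.

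**[Ge]** S. M. Gersten, *A presentation for the special automorphism group of a free group*, J. Pure Appl. Algebra 33 (1984), 269–279.

**[Gr]** E. K. Grossman, *On the residual finiteness of certain mapping class groups*, J. London Math. Soc. (2) 9 (1974), 160–164.

**[KM]** S. Krstić, J. McCool, *Presenting $\mathrm{GL}_n(k\langle T\rangle)$*, J. Pure Appl. Algebra 141 (1999).

**[Ko]** E. I. Khukhro, V. D. Mazurov (eds.), *The Kourovka Notebook*, arXiv:1401.0300.

**[LB]** A. Le Boudec, *Free abelian quotients of commensurators*, arXiv:2609.35323.

**[LS]** R. C. Lyndon, P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

**[Ma]** H. Matui, *Some remarks on topological full groups of Cantor minimal systems*, Internat. J. Math. 17 (2006).
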